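\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sS}{\mathscr{S}}

\begin{document}

\title{Locally compact quantizations of real simple Lie groups with a compact Cartan subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct a von Neumann algebraic $q$-deformation, with comultiplication and Haar weight, for every real form of equal rank of a simply connected complex simple Lie group. It is a measured quantum groupoid with finitely many units. For $Spin(2n,1)$ we obtain a locally compact quantum group, which for $n=1$ is the extended quantum $SU(1,1)$ of Koelink and Kustermans. The construction starts from higher rank analogues of the equatorial Podle\'s sphere.
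\end{abstract}

\noindent AMS 2020 \emph{Mathematics subject classification}: 46L67, 17B37, 20G42

\section*{Introduction}

Fix $0<q<1$. Compact and complex semisimple Lie groups have $q$-deformations which are locally compact quantum groups \cite{KV}. For the other real forms, the deformed Hopf $^*$-algebras are easy to write down, but they are hard to integrate. Woronowicz showed that for $SU(1,1)$ the comultiplication does not exist on the operator level \cite{Wor}. Korogodsky proposed to add a second component to the group \cite{Kor}, and Koelink and Kustermans constructed a locally compact quantum group along these lines \cite{KK}. De Commer then recovered it from the action of $SU_q(2)$ on the quantum projective plane \cite{DC2}, the homogeneous space whose equivariant Morita class is determined in \cite{DC1}. To our knowledge, this has remained the only non-compact, non-complex simple case in which the standard deformation has been integrated (see \cite[Section 6]{FY}). Here we treat all real forms with a compact Cartan subgroup.

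Let $G$ be a simply connected compact simple Lie group, with maximal torus $T$ and Weyl group $W$. Let $I\subseteq T$ be a $W$-orbit of elements whose square is central. For $x,y\in I$ put
\[G_{xy}=\{g\in G_{\mathbb C}\mid g^*xg=y\}.\]
These sets form a groupoid over $I$. Its isotropy groups are real forms of $G_{\mathbb C}$ containing $T$, and every real form with a compact Cartan subgroup arises in this way. This covers $SU(m,n)$, $Sp(2n,\mathbb R)$, $Sp(m,n)$, $Spin^*(2n)$, $Spin(m,n)$ for $mn$ even, $E_{6(2)}$, $E_{6(-14)}$, and all real forms of $G_2,F_4,E_7,E_8$.

Let $U$ be the matrix of coordinate functions of $G_q$. We write $\Pol_q(G_{xy})$ for the algebra $\Pol(G_q)$ with the new involution determined by $U^*xU=y$. Thus $\Pol_q(G_{xx})$ is the standard Hopf $^*$-algebra deforming the real form $G_{xx}$. For a dominant weight $\lambda$, let $\gamma_\lambda$ be the corner entry of $U$, between the lowest and the highest weight vector of $V_\lambda$.

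\begin{Theorem}\label{Theo1}
There exist a Hilbert space $\sM=\bigoplus_{x,y\in I}\sM_{xy}$, a von Neumann algebra $P\subseteq B(\sM)$ containing the projections onto the summands, a comultiplication $\Gamma$ and a weight $\varphi$ on $P$, with the following properties.
\begin{enumerate}
\item $(P,\Gamma,\varphi)$ is a unimodular measured quantum groupoid with base $\mathbb C^I$ (Definition \ref{DefQG}). The weight $\varphi$ is infinite unless $I$ is central.
\item Each $\Pol_q(G_{xy})$ has a faithful $^*$-representation on a dense subspace $\sS_{xy}\subseteq\sM_{xy}$. Write $u$ for their direct sum. For $f\in\Pol(G_q)$ the closure $\bar u(f)$ is affiliated with $P$, and
\[\Gamma(\bar u(f))=u(f_{(1)})\otimes u(f_{(2)})\qquad\text{on each }\sS_{xy}\odot\sS_{yz}.\]
\item Let $Q\subseteq P$ be a von Neumann subalgebra which contains the projections onto the $\sM_{xy}$, with which the $\bar u(\gamma_\lambda)$ are affiliated, and which satisfies $\Gamma(Q)\subseteq Q\otimes Q$. Then $Q=P$.
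\item $P\cong B(\ell^2)\otimes L^\infty(T)$, and $\varphi$ is a multiple of $\int_T\Tr\big(|\bar u(\gamma_\rho)|^2\,\cdot\,\big)\,dt$.
\end{enumerate}
\end{Theorem}

The general theory \cite{Les,Eno} then provides an antipode, a regular representation and a Pontryagin dual. For one infinite family, the base can be removed.

\begin{Theorem}\label{Theo2}
Let $G=Spin(2n+1)$ with $n\geq1$, and let $x\in T$ have centralizer $Spin(2n)$, so that $G_{xx}=Spin(2n,1)$ and $I=\{x,-x\}$. There is a non-compact unimodular locally compact quantum group $(\tilde P,\Gamma,\varphi)$, acting on $\sM_{xx}\oplus\sM_{x,-x}$, which quantizes the group $G_{xx}\cup G_{x,-x}$ in the following sense. The grading operator $\epsilon$ lies in $\tilde P$ and satisfies $\Gamma(\epsilon)=\epsilon\otimes\epsilon$. The two summands carry faithful $^*$-representations of $\Pol_q(G_{xx})$ and $\Pol_q(G_{x,-x})$, and statements 2, 3 and 4 of Theorem \ref{Theo1} hold for $\tilde P$, the formula for $\Gamma$ being valid on the full algebraic tensor product of the domains.
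\end{Theorem}

\noindent\emph{Remarks:} For $n=1$ our construction is that of \cite{DC2}, and so gives the quantum group of \cite{KK}. For $n=2$ it gives a quantum de Sitter group. For the real forms outside this family we obtain a groupoid, and we do not claim that a quantum group exists. Real forms without a compact Cartan subgroup, such as $SL(3,\mathbb R)$, are not treated.

Classically, $I$ labels the open orbits of $G_{xx}$ in the flag manifold, so $\bigcup_yG_{xy}\,AN$ is dense in $G_{\mathbb C}$ while $G_{xx}AN$ is not. This explains why all the components $G_{xy}$ appear.

The proof goes as follows. We construct an ergodic action $\alpha$ of $G_q$ on a direct sum $N=\bigoplus_{x\in I}B(H_x)$, generated by a solution $Z$ of the reflection equation. Decomposing $\alpha$ into irreducible representations of $N$ produces the spaces $\sM_{xy}$, and composing intertwiners produces $\Gamma$. On $H_x$ there is an indefinite Cholesky factorization $Z=L^*xL$. The coordinates of the real group are then the entries of
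\[u=L\,U\,\alpha(L)^{-1}.\]
The outer factors are unbounded, and they act on different domains. The main analytic point is that the product nevertheless has a dense invariant domain.

The idea of building a quantum group from an action on a type I factor is due to De Commer \cite{DC3,DC2}. Section 2 extends it to finite sums of type I factors, with a direct proof. Reflection equation algebras with a signature, and their Cholesky factorization, were studied by De Commer with Matassa and with Moore \cite{DCM,DCMo}. Related unitary highest weight modules occur in \cite{DCN,Hos}. Parts of Section 3 overlap with these works, and we prove what we need. A different quantization of real groups, by coideals instead of quantum groups, is developed in \cite{DC4}.

The \emph{first section} collects known facts. In the \emph{second section} we construct a quantum groupoid from an action, and in the \emph{third section} we construct the action. The \emph{fourth section} introduces the coordinates, and the \emph{fifth section} contains the proofs of the two theorems.

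\section*{Notations}

We write $\Sigma\supseteq\Sigma^+$ for the roots and positive roots, $\alpha_i$ and $\varpi_i$ for the simple roots and fundamental weights, $\Lambda$ for the weight lattice, $\rho=\sum\varpi_i$, and $w_0$ for the longest element of $W$. We put $q_i=q^{(\alpha_i,\alpha_i)/2}$. The value of $t\in T_{\mathbb C}$ on $\mu\in\Lambda$ is $t^\mu$. For a real weight $\xi$, the element $q^\xi\in T_{\mathbb C}$ is given by $\mu\mapsto q^{(\xi,\mu)}$. The \emph{phase} of $t$ is its component in $T$.

All $x\in I$ have the same square $c$, and $x^\beta=\pm1$ for every root $\beta$. Put $\Sigma_x=\{\beta\in\Sigma\mid x^\beta=1\}$. Since $G$ is simply connected, the Weyl group $W_x$ of $\Sigma_x$ is the stabilizer of $x$. Let $\rho_x$ be half the sum of $\Sigma_x\cap\Sigma^+$, and put $t_x=xq^{2\rho-2\rho_x}$. Define integers $n_x(\nu)$ by
\[\prod_{\beta\in\Sigma^+\setminus\Sigma_x}(1-e^{-\beta})^{-1}=\sum_\nu n_x(\nu)e^{-\nu}.\]

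Inner products are linear on the right, and $\xi\eta^*$ is a rank one operator. The symbol $\odot$ is the algebraic tensor product. We use leg numbering and Sweedler notation.

\section{Preliminaries}

\subsection{Quantum groupoids with finite base}

\begin{Def}\label{DefQG}
A \emph{unimodular measured quantum groupoid with base $\mathbb C^I$} consists of a von Neumann algebra $P$, two commuting partitions of unity $(s_x)_{x\in I}$ and $(r_x)_{x\in I}$ by non-zero projections, and the following data.
\begin{itemize}
\item An injective normal coassociative $^*$-homomorphism $\Gamma:P\to P\otimes P$ with
\[\Gamma(1)=\sum_yr_y\otimes s_y,\quad\Gamma(s_x)=\Gamma(1)(s_x\otimes1),\quad\Gamma(r_x)=\Gamma(1)(1\otimes r_x).\]
\item A normal semifinite faithful weight $\varphi$, with all $s_x,r_x$ in its centralizer, such that for $X\geq0$ with $\varphi(X)<\infty$,
\[(\id\otimes\varphi)\Gamma(X)=\sum_x\varphi(s_xXs_x)s_x,\qquad(\varphi\otimes\id)\Gamma(X)=\sum_x\varphi(r_xXr_x)r_x.\]
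\end{itemize}
\end{Def}

This is a special case of the notion in \cite{Les,Eno}. The two right hand sides are the invariant operator valued weights, and the base carries the counting measure. For $|I|=1$ it is a unimodular locally compact quantum group \cite{KV}.

\subsection{Quantized enveloping algebras}

Let $\cU=U_q(\mathfrak g)$ be generated by $E_i,F_i$ and $K_\mu$ for $\mu\in\Lambda$, with the conventions of \cite{Jan}. Thus $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$, where $K_i=K_{\alpha_i}$. The compact involution is given by $E_i^*=F_iK_i$ and $K_\mu^*=K_\mu$, so that
\begin{equation}\label{EqComm}
E_iE_j^*-q^{-(\alpha_i,\alpha_j)}E_j^*E_i=\delta_{ij}\frac{K_i^2-1}{q_i-q_i^{-1}}.
\end{equation}
The letter $V$ denotes a finite-dimensional unitary module of type 1, with character $\chi_V$. The irreducible one of highest weight $\lambda$ is $V_\lambda$, with unit highest weight vector $v_\lambda$.

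The $R$-matrix satisfies $R\Delta=\Delta^{\mathrm{op}}R$, $(\Delta\otimes\id)R=R_{13}R_{23}$, $(\id\otimes\Delta)R=R_{13}R_{12}$ and $R^*=R_{21}$. It has the form
\[R_{21}=\Theta\,q^{-(\cdot,\cdot)},\qquad R=q^{-(\cdot,\cdot)}\,\Theta^*.\]
Here $\Theta=1+\sum_{\nu>0}\Theta_\nu$ with $\Theta_\nu\in\cU^-_{-\nu}\odot\cU^+_\nu$, and $\Theta_{\alpha_i}$ is a non-zero multiple of $F_i\otimes E_i$.

We say that a vector in a module has \emph{weight} $t\in T_{\mathbb C}$ if each $K_{-2\mu}$ acts on it by $t^\mu$. So $E_i^*$ multiplies weights by $q^{2\alpha_i}$. For vectors of $V$ we keep the additive weight $\wt(v)\in\Lambda$. We use the following standard facts (see \cite{Jos,VY}).
\begin{itemize}
\item[(U1)] If $Y\in B(V)\odot\cU$ commutes with $\Delta(\cU)$, its quantum trace over $V$ is central. The quantum trace of $R_{21}R$ acts on a module of highest weight $t$ as the scalar $\chi_V(tq^{-2\rho})$.
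\item[(U2)] If $\beta\in\Sigma^+$ and $(tq^{-2\rho})^\beta=q^{-(\beta,\beta)}$, the Verma module of highest weight $t$ contains a Verma module of highest weight $tq^{2\beta}$. This is the usual consequence of the quantum Shapovalov determinant \cite{DK}.
\end{itemize}

\subsection{The compact quantum group $G_q$}

The algebra $\Pol(G_q)$ is spanned by the entries $U_{v,w}=\langle v,\,\cdot\,w\rangle$ of the unitaries $U=U^V\in B(V)\odot\Pol(G_q)$. We call a family $X^V$, natural in $V$, \emph{multiplicative} if $X^{V\otimes V'}=X^V_{13}X^{V'}_{23}$. Multiplicative families with $X^{\mathbb C}=1$ are the same as unital homomorphisms from $\Pol(G_q)$.

We write $M=L^\infty(G_q)$ and $h$ for the Haar state. Since $G_q$ is co-amenable, there is only one C$^*$-algebra $C(G_q)$. We denote its representations by their Hilbert spaces, and form tensor products using $\Delta$. The following facts can be found in \cite{KS,NT,RY,HLT}.
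\begin{itemize}
\item[(G1)] $\gamma_\lambda$ is normal, and $\gamma_\lambda$ and $|\gamma_\lambda|$ both satisfy
\[\gamma_\lambda U_{v,w}=q^{(w_0\lambda,\wt v)-(\lambda,\wt w)}U_{v,w}\gamma_\lambda.\]
The entries in the lowest weight rows of the $U^{V_\lambda}$ generate $\Pol(G_q)$ as a $^*$-algebra.
\item[(G2)] Let $\sK_i=\ell^2(\mathbb N)$ be the standard representation through $SU_{q_i}(2)$. It weakly contains the counit. For any reduced word of $w_0$, put $\sK_{w_0}=\sK_{i_1}\otimes\cdots\otimes\sK_{i_l}$. Then $\sK_{w_0}\otimes L^2(T)$ gives an isomorphism $M\cong B(\sK_{w_0})\otimes L^\infty(T)$. Here the $\gamma_\lambda$ are injective, and $h$ is a multiple of $\int_T\Tr(|\gamma_\rho|^2\,\cdot\,)\,dt$. In particular
\[\sigma^h_s(U_{v,w})=q^{-2is(\rho,\wt v+\wt w)}U_{v,w}.\]
\item[(G3)] $\Pol(G_q)$ is noetherian. Every non-zero prime ideal which is invariant under left and right translation by $T$ contains $\gamma_\rho$ or $\gamma_\rho^*$.
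\end{itemize}

\section{Quantum groupoids from actions on sums of type I factors}\label{SecRefl}

In this section $I$ may be any finite set. Let $\alpha:N\to N\otimes M$ be an ergodic action on $N=\bigoplus_{x\in I}B(H_x)$. Put $H=\bigoplus H_x$, with central projections $1_x\in N$. Let $\omega=(\id\otimes h)\alpha=\Tr(d\,\cdot\,)$ be the invariant state. We make one assumption.
\begin{itemize}
\item[(A)] The action of $T$ on $N$ is implemented by unitary representations on the $H_x$, and on each $H_x$ the density $d$ is a positive multiple of $K_{-2\rho}$.
\end{itemize}
Choose an orthonormal basis $(\xi_k)$ of $T$-eigenvectors with $\xi_k\in H_{y(k)}$ and $d\xi_k=d_k\xi_k$. In each $H_y$ single out one basis vector $e_y$, with eigenvalue $d_y$. Put
\[p_y=e_ye_y^*,\qquad p=\sum_yp_y,\qquad a_k=\xi_ke_{y(k)}^*,\]
and define
\[P=\alpha(p)\big(B(H)\otimes M\big)\alpha(p),\qquad s_x=(1_x\otimes1)\alpha(p),\qquad r_y=\alpha(p_y).\]
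We have $s_xr_y\neq0$, since $(\id\otimes h)(s_xr_y)=\omega(p_y)1_x$.

\subsection{The comultiplication}

For a normal representation $\sK$ of $M$, let $N$ act on $H_x\otimes\sK$ through $\alpha$, and put
\[\sM_{xy}(\sK)=\mathrm{Hom}_N(H_y,H_x\otimes\sK),\qquad\sM(\sK)=\bigoplus_{x,y}\sM_{xy}(\sK).\]
The map $m\mapsto me_y$ identifies $\sM_{xy}(\sK)$ with $s_xr_y(H\otimes\sK)$. So $P$ acts on $\sM(\sK)$, and its commutant is the image of the commutant of $M$ on $\sK$.

Since $H_x\otimes\sK\cong\bigoplus_y\sM_{xy}(\sK)\otimes H_y$ as $N$-modules, composition of intertwiners gives a unitary
\begin{equation}\label{EqComp}
\bigoplus_y\sM_{xy}(\sK)\otimes\sM_{yz}(\sK')\to\sM_{xz}(\sK\otimes\sK'),\qquad m\otimes m'\mapsto(m\otimes1)m'.
\end{equation}
Let $\Gamma(X)$ be the action of $X\in P$ on $\sM(\sK\otimes\sK')$, transported by this unitary. Explicitly, $\Gamma(X)\in B(H)\otimes M\otimes B(H)\otimes M$ has, with respect to its third leg, the matrix entries
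\begin{equation}\label{EqGamma}
\Gamma(X)_{kl}=(\alpha(a_k)^*\otimes1)\,(\id\otimes\Delta)(X)\,(\alpha(a_l)\otimes1).
\end{equation}
So $\Gamma$ is an injective normal $^*$-homomorphism into $P\otimes P$. It is coassociative because composition is associative. The formulas for $\Gamma(1)$, $\Gamma(s_x)$ and $\Gamma(r_x)$ are read off from \eqref{EqComp}.

\subsection{The Haar weight}

Put $\Phi=\Tr(d^{-1}\,\cdot\,)\otimes h$ on $B(H)\otimes M$. If $a\in N$ has finite spectral support and $T$-degree $\nu$, then $\alpha(a)$ is a sum of terms $a'\otimes U_{v,w}$ with $a'$ of degree $\wt v$ and with $\wt w=\nu$. So (A) and (G2) give
\begin{equation}\label{EqMod}
\sigma^\Phi_s\circ\alpha=\alpha\circ\sigma_s^\omega.
\end{equation}
Hence the $r_y$ and $s_x$ lie in the centralizer of $\Phi$, and
\[\varphi(X)=\sum_yd_y^{-1}\Phi(r_yXr_y)\]
is a normal semifinite faithful weight on $P$. Note that $\varphi(r_y)=\Tr(d^{-1})$.

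\begin{Lem}\label{LemOrth}
For $\theta\in\Dom(d^{-1/2})$ and $\zeta\in\alpha(p)(H\otimes\sK)$,
\[\sum_kd_k^{-1}\|(\theta^*\otimes1)\alpha(a_k)\zeta\|^2=\sum_x\|d^{-1/2}1_x\theta\|^2\,\|s_x\zeta\|^2.\]
\end{Lem}

\begin{proof}
Let $\Omega\in L^2(N,\omega)$ be the cyclic vector. The map $\Xi:a\Omega\otimes\kappa\mapsto\alpha(a)(\Omega\otimes\kappa)$ on $L^2(N,\omega)\otimes\sK$ is isometric by invariance of $\omega$. It is surjective because $\alpha(N)(1\otimes M)$ spans a dense subspace of $N\otimes M$.

Assume first that $\theta\in\Dom(d^{-1})$. Define $J:H\to L^2(N,\omega)$ by $J\eta=\sum_x(1_x\eta)(d^{-1}1_x\theta)^*\Omega$. Then $\|(J\otimes1)\zeta\|^2$ is the right hand side. The vectors $d_k^{-1/2}\xi_j\xi_k^*\Omega$ with $y(j)=y(k)$ form an orthonormal basis of $L^2(N,\omega)$. In this basis the components of $\Xi^*(J\otimes1)\zeta$ are
\[d_k^{-1/2}(\theta^*\otimes1)\alpha(\xi_k\xi_j^*)\zeta.\]
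They vanish unless $\xi_j=e_{y(k)}$, so the identity is Parseval's. It extends to $\Dom(d^{-1/2})$ by approximation in the graph norm.
\end{proof}

\begin{Prop}\label{PropRefl}
$(P,\Gamma,\varphi)$ is a unimodular measured quantum groupoid with base $\mathbb C^I$.
\end{Prop}

\begin{proof}
Only invariance remains to be shown. Let $X\in P$ be positive with $\Phi(X)<\infty$.

Write $(\id\otimes h)(X)=\sum_n\theta_n\theta_n^*$. Then $\sum_n\|d^{-1/2}\theta_n\|^2=\Phi(X)$. By \eqref{EqGamma}, the invariance of $h$ and Lemma \ref{LemOrth},
\[(\id\otimes\Phi)\Gamma(X)=\sum_{n,k}d_k^{-1}\alpha(a_k)^*(\theta_n\theta_n^*\otimes1)\alpha(a_k)=\sum_x\Phi(s_xXs_x)s_x.\]
Apply this to $d_y^{-1}r_yXr_y$ and sum over $y$. This gives the left invariance of $\varphi$.

For right invariance, put $n=\sum_y\varphi(r_yXr_y)p_y\in N$, and let $a,b\in N$ be $T$-homogeneous. By \eqref{EqMod} and the KMS condition,
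\begin{align*}
\Phi(\alpha(a)^*X\alpha(b))&=\Phi\big(X\alpha(p\,b\,da^*d^{-1}p)\big)\\
&=\sum_y\Phi(Xr_y)\,d_y^{-1}\langle e_y,bda^*e_y\rangle=\omega(a^*nb).
\end{align*}
Suppose moreover that $a$ and $b$ have finite spectral support, and write $\alpha(b)=b_{(0)}\otimes b_{(1)}$. We have
\[b\otimes1=\alpha(b_{(0)})(1\otimes S(b_{(1)})),\qquad\alpha(b)\otimes1=(\id\otimes\Delta)(\alpha(b_{(0)}))(1\otimes1\otimes S(b_{(1)})).\]
Using the invariance of $h$, and then that of $\omega$, we find
\begin{align*}
(\Phi\otimes\id)\big((\alpha(a)^*\otimes1)(\id\otimes\Delta)(X)(\alpha(b)\otimes1)\big)
&=\omega(a_{(0)}^*nb_{(0)})\,S(a_{(1)})^*S(b_{(1)})\\
&=(\omega\otimes\id)\big((a^*\otimes1)\alpha(n)(b\otimes1)\big).
\end{align*}

Let $\psi$ be a faithful normal state on $M$. Then $(\id\otimes\Delta)(X)$ is integrable for $\Phi\otimes\psi$. Moreover $\alpha(b)\otimes1$ is an eigenoperator of the modular group of $\Phi\otimes\psi$, with eigenvalue determined by the degree of $b$. So right multiplication by it on the GNS space is bounded, and depends $\sigma$-weakly continuously on $b$ of a fixed degree. Hence the outer terms above are equal for all homogeneous $a,b\in N$.

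Take $a=a_k$ and $b=a_l$. By \eqref{EqGamma},
\[(\Phi\otimes\id)(\Gamma(X)_{kl})=d_{y(k)}(\xi_k^*\otimes1)\alpha(n)(\xi_l\otimes1).\]
So the closed form $(\varphi\otimes\id)\Gamma(X)$ agrees on a dense subspace with the bounded operator $\alpha(n)=\sum_y\varphi(r_yXr_y)r_y$. It is therefore equal to it.
\end{proof}

\section{Higher rank equatorial Podle\'s spheres}\label{SecSph}

We return to the orbit $I\subseteq T$, and construct an action to which Section \ref{SecRefl} applies.

\subsection{The reflection equation algebra}

Let $\cU^{\mathrm{ev}}\subseteq\cU$ be generated by the $E_i$, $E_i^*$ and $K_{2\mu}$. Since $c^{\alpha_i}=1$, it has an involution which interchanges $E_i$ and $E_i^*$ and satisfies $K_{2\mu}^*=c^\mu K_{2\mu}$. From now on we use this involution. Put
\[Z=R_{21}R=\Theta D\Theta^*\in B(V)\odot\cU^{\mathrm{ev}},\]
where $D$ acts as $K_{-2\mu}$ on the weight space $V[\mu]$. Then $Z^*=c^{-1}Z$, with $c$ acting on $V$. Let $\cA$ be the $^*$-algebra generated by the entries of all the $Z$.

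As $Z$ commutes with $\Delta(\cU)$, the adjoint action $X\rhd a=X_{(1)}aS(X_{(2)})$ preserves $\cA$. It comes from the $^*$-preserving coaction
\[\alpha:\cA\to\cA\odot\Pol(G_q),\qquad(\id\otimes\alpha)(Z)=U_{13}^*Z_{12}U_{13}.\]
By triangularity, $Z_\lambda:=\langle v_\lambda,Zv_\lambda\rangle$ equals $K_{-2\lambda}$, and $\langle v_{\varpi_i},ZF_iv_{\varpi_i}\rangle$ is a non-zero multiple of $Z_{\varpi_i}E_i^*$. So $\cU^{\mathrm{ev}}$ is the localization of $\cA$ at the elements $Z_\lambda$, which $q$-commute with all homogeneous elements.

A Verma module for $\cU^{\mathrm{ev}}$ of highest weight $t$ extends to $\cU$ once a square root of $t$ is chosen. If the phase of $t$ has square $c$, it carries an invariant Hermitian form, normalized on the highest weight vector. The radical of this form is the maximal submodule. We write $\cD(t)$ for the irreducible quotient, and $\cD_y=\cD(t_y)$. If the form on $\cD(t)$ is positive, then $\cA$ acts by bounded operators. Indeed, by (U1) the quantum trace of $Z^*Z$ acts as a scalar, and it is a combination of all the $Z_{kl}^*Z_{kl}$ with positive coefficients.

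\subsection{A unitary highest weight module}

The proof of the next lemma is Jantzen's translation argument.

\begin{Lem}\label{LemChar}
For $y\in I$, the weight $t_yq^{2\nu}$ has multiplicity $n_y(\nu)$ in $\cD_y$.
\end{Lem}

\begin{proof}
For a real weight $\xi$, let $\cV(\xi)$ be the Verma module of highest weight $yq^{2\rho-2\xi}$. We give it the formal character $e^{\xi-\rho}\prod_{\beta>0}(1-e^{-\beta})^{-1}$. By (U1), the quantum traces of $Z$ act in the same way on $\cV(\xi)$ and $\cV(\xi')$ if and only if $\xi'\in W_y\xi$. Hence
\[\ch\,\cD_y=\sum_{w\in W_y}c_w\,\ch\,\cV(w\rho_y),\qquad c_1=1.\]

Let $\beta$ be a simple root of $\Sigma_y\cap\Sigma^+$. By (U2), $\cD_y$ is a quotient of $\cV(\rho_y)/\cV(s_\beta\rho_y)$. Choose a $\Sigma_y$-dominant $\xi\in\rho_y+\Lambda$ with stabilizer $\{1,s_\beta\}$ in $W_y$. This is possible since $\beta^\vee$ takes the value $-1$ on $\Lambda$. Let $V$ be irreducible with extremal weight $\xi-\rho_y$. Let $\mathcal T$ be the exact functor which tensors with $V$ and then projects onto the generalized central character of $\cV(\xi)$.

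For $w,w'\in W_y$ we have $\|w'\xi-w\rho_y\|\geq\|\xi-\rho_y\|$, with equality only if $w'\xi=w\xi$. No weight of $V$ is longer than $\xi-\rho_y$. It follows that $\ch\,\mathcal T\cV(w\rho_y)=\ch\,\cV(w\xi)$.

In particular $\mathcal T$ kills $\cV(\rho_y)/\cV(s_\beta\rho_y)$, and hence $\cD_y$. So $\sum_wc_we^{w\xi}=0$, that is, $c_{ws_\beta}=-c_w$. Thus $c_w=\sgn(w)$, and the Weyl denominator formula for $\Sigma_y$ finishes the proof.
\end{proof}

\begin{Lem}\label{LemUnit}
For some $x\in I$, the Hermitian form on $\cD_x$ is positive definite.
\end{Lem}

\begin{proof}
If $I$ is central, $\cD_x$ is one-dimensional. Otherwise, by the Borel--de Siebenthal classification \cite[Chapter VI]{Kna}, we can choose $x\in I$ such that $x^{\alpha_i}=-1$ for exactly one index $i=i_0$, and $\alpha_{i_0}$ has coefficient at most 2 in the highest root. Then $\Sigma^+\setminus\Sigma_x$ consists of the roots in which $\alpha_{i_0}$ has coefficient 1, and $(\rho_x-\rho,\alpha_j)=0$ for $j\neq i_0$.

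Replace $E_{i_0}$ by $(q_{i_0}^{-1}-q_{i_0})^{1/2}E_{i_0}$. Fix $\nu$, and apply all words of total degree $\nu$ in the $E_i^*$ to the highest weight vector. Let $B(q)$ be the Gram matrix of these vectors. It is computed from \eqref{EqComm}, where $K_i^2$ acts at depth $\nu'$ as $x^{\alpha_i}q^{2(\rho_x-\rho-\nu',\alpha_i)}$. So $B(q)$ extends continuously to $q=1$. The matrix $B(1)$ is computed from the relations
\[[E_i,E_j^*]=0\ \ (i\neq j),\qquad[E_{i_0},E_{i_0}^*]=2,\qquad[E_j,E_j^*]=-(\nu',\alpha_j^\vee)\ \ (j\neq i_0).\]

These relations have a unitary model. Let $\mathfrak l\subseteq\mathfrak g$ be the Levi subalgebra of the $\alpha_j$ with $j\neq i_0$. Let $\mathfrak g_{-1}$ be the sum of the root spaces in which $\alpha_{i_0}$ has coefficient $-1$. It is an irreducible unitary $\mathfrak l$-module of highest weight $-\alpha_{i_0}$. On the symmetric Fock space of $\mathfrak g_{-1}$, let $E_j$ and $E_j^*$ act as the Chevalley generators of $\mathfrak l$. Let $E_{i_0}^*$ act as $\sqrt2$ times the creation operator of the unit highest weight vector, and $E_{i_0}$ as its adjoint. The relations hold, and the vacuum is killed by all $E_i$. Iterated commutators of the $E_i^*$ give all creation operators, so the words span the algebraic Fock space.

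Hence $B(1)$ is positive semidefinite of rank $n_x(\nu)$. By Lemma \ref{LemChar}, $B(q)$ has the same rank for all $0<q<1$. A continuous path of Hermitian matrices of constant rank has constant signature, so $B(q)\geq0$.
\end{proof}

\subsection{The von Neumann algebra}

\begin{Prop}\label{PropN}
All the $\cD_y$ with $y\in I$ are unitary. Let $H_y$ be their completions. The coaction on $\cA$ extends to an ergodic action $\alpha$ of $G_q$ on $N=\bigoplus_{y\in I}B(H_y)$, in which $\cA$ is $\sigma$-weakly dense. The invariant state has density $C|Z_\rho|$ for one constant $C>0$. In particular (A) holds.
\end{Prop}

\begin{proof}
Let $\pi$ be the bounded representation of $\cA$ on the Hilbert space $H_x$ given by Lemma \ref{LemUnit}. Define $N$ to be the von Neumann algebra generated by $(\pi\otimes\id)\alpha(\cA)$ in $B(H_x)\otimes M$. Then $\id\otimes\Delta$ restricts to an action on $N$ which extends $\alpha$. Invariant elements of $\cA$ are central in $\cU$, so $\id\otimes h$ maps $N$ to the scalars. Thus the action is ergodic, with a faithful normal invariant state $\omega$.

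\emph{The spectrum of the $Z_\lambda$.} By the orthogonality relations and (U1),
\[\omega(Z_\lambda)=\chi_{V_\lambda}(xq^{-2\rho_x})\big/\chi_{V_\lambda}(q^{-2\rho}).\]
The element $xq^{-2\rho_x}$ is regular, and its $W$-orbit consists of the $yq^{-2w\rho_y}$ with $y\in I$ and $w\in W_y$. Apply the Weyl character formula, and sum over each $W_y$ with the denominator formula. We get non-zero constants $C_y$, all of the same modulus $C$, such that for every dominant $\lambda$
\[\omega(Z_\lambda)=\sum_{y\in I}\frac{C_y\,t_y^{\lambda+\rho}}{\prod_{\beta\in\Sigma^+\setminus\Sigma_y}(1-q^{2(\lambda+\rho,\beta)})}=\sum_{y,\nu}C_y\,n_y(\nu)\,(t_yq^{2\nu})^{\lambda+\rho}.\]
The series converges absolutely. The operators $x^{-\varpi_i}Z_{\varpi_i}$ are bounded, self-adjoint and commute, and the numbers $(x^{-1}t_yq^{2\nu})^{\varpi_i}$ are real and bounded. A compactly supported measure on a real vector space is determined by its moments. So the joint distribution of the $Z_\lambda$ under $\omega$ is atomic, with
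\begin{equation}\label{EqMass}
\text{mass }C\,n_y(\nu)\,|t^\rho|\quad\text{at }t=t_yq^{2\nu}.
\end{equation}
In particular the $Z_\lambda$ are injective.

\emph{The structure of $N$.} In a normal representation of $N$, the joint eigenvectors of the $Z_\lambda$ span a dense subspace. This subspace is $\cA$-invariant and the $Z_\lambda$ are invertible on it, so it is a unitary $\cU^{\mathrm{ev}}$-module. By \eqref{EqMass} its weights are bounded above. It is therefore an orthogonal sum of modules $\cD(t)$. Their completions are irreducible under $\cA$, and inequivalent for different $t$, since an intertwiner preserves weights. So $N$ is a direct sum of the type I factors acting on certain completed modules $\cD(t)$. The torus acts through the grading of these modules.

\emph{The density.} Write $\omega=\Tr(d\,\cdot\,)$. By $T$-invariance, $d$ preserves the weight spaces, which are finite-dimensional. If $a\in\cA$ has degree $-\alpha_i$, then
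\[0=\omega(E_i\rhd a)=\omega(E_ia-q_i^{-2}aE_i).\]
Take $a=Z_\rho a'Z_\rho$. Since $E_iZ_\rho$ and $Z_\rho E_i$ lie in $\cA$, the identity extends to all $a'\in N$ of degree $-\alpha_i$. Rank one operators $a'$ give $dE_i=q_i^{-2}E_id$. The operator $|Z_\rho|$ satisfies the same relation, so $d$ is a multiple of $|Z_\rho|$ on each summand.

\emph{The summands.} By \eqref{EqMass}, $t_y$ is a weight of $N$, and no higher weight of phase $y$ occurs. So $\cD_y$ is a summand, it is the only one containing $t_y$, and $d=C|Z_\rho|$ on it. By Lemma \ref{LemChar}, the $\cD_y$ then account for all the mass in \eqref{EqMass}. Hence there are no other summands.
\end{proof}

For $SU(2)$ and $x=\mathrm{diag}(i,-i)$, the quantum trace of the $2\times2$ matrix $Z$ vanishes. We then get the equatorial Podle\'s sphere with its two hemispheres.

\section{The coordinate functions}\label{SecCoord}

We apply Section \ref{SecRefl} to the action of Proposition \ref{PropN}, taking $e_y$ to be the highest weight vector. Then $p_y$ is the joint spectral projection of the $Z_\lambda$ at $t_y$.

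Let $A$ be the norm closure of $\cA$ in $N$. The element $Z_\rho$ is compact and injective on $H$, so $A$ contains the compact operators of each $H_y$. Hence a representation of $A$ extends to a normal representation of $N$ exactly when $Z_\rho$ is injective in it. Call a representation $\sK$ of $C(G_q)$ \emph{admissible} if $\alpha(Z_\rho)$ is injective on $H\otimes\sK$. Normal representations of $M$ are admissible. The spaces $\sM_{xy}(\sK)$ and the unitary \eqref{EqComp} make sense for all admissible representations, and these are closed under tensor products.

\subsection{Smooth intertwiners}

Put $b=|Z_\rho|$. For a Hilbert space $\sK$, let
\[(H_x\otimes\sK)^\infty=\bigcap_n\Dom(b^{-n}\otimes1),\]
with its Fr\'echet topology. The algebra $\cA$ and all real powers of the $|Z_\lambda|$ act continuously on this space. So does $\alpha(\cA)$ when $\sK$ is a representation of $C(G_q)$. We define
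\[L=|D|^{1/2}\Theta^*,\]
which acts invertibly on $V\odot\cD_x$ and on $V\odot(H_x\otimes\sK)^\infty$.

\begin{Lem}\label{LemL}
The family $L$ is multiplicative. On $H_x$ it satisfies $Z=L^*xL$, and for two matrix legs $1$ and $2$,
\begin{equation}\label{EqZL}
Z_1L_2=L_2\,R_{21}Z_1R_{21}^{-1}.
\end{equation}
Moreover, $g=LU$ is multiplicative and satisfies $\alpha(Z)_1\,g_2=g_2\,R_{21}\alpha(Z)_1R_{21}^{-1}$.
\end{Lem}

\begin{proof}
On $\cD_x$ we have $D=x|D|$, which gives $Z=L^*xL$. Extend $\cD_x$ to a $\cU$-module. Then $R=D^{1/2}\Theta^*$ equals $\tau L$, where $\tau\in T$ is a square root of $x$ acting on $V$. So multiplicativity follows from $(\Delta\otimes\id)R=R_{13}R_{23}$.

Call the module leg $3$. Since $Z_{13}$ commutes with $\Delta(\cU)$ on the legs $1$ and $3$, it commutes with $R_{23}R_{21}$. This is \eqref{EqZL}.

The entries of $L$ commute with those of $U$, so $g$ is multiplicative. Finally, $R_{21}U_2U_1=U_1U_2R_{21}$ gives
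\[U_1^*Z_1U_1L_2U_2=L_2U_1^*R_{21}Z_1U_2U_1R_{21}^{-1}=L_2U_2R_{21}U_1^*Z_1U_1R_{21}^{-1}.\qedhere\]
\end{proof}

For admissible $\sK$, put
\[\sS_{xy}(\sK)=\{m\in\sM_{xy}(\sK)\mid me_y\in(H_x\otimes\sK)^\infty\}.\]
Since $\cD_y=\cA e_y$, such an $m$ maps all of $\cD_y$ into $(H_x\otimes\sK)^\infty$.

\begin{Prop}\label{PropU}
There is a $^*$-representation $u$ of $\Pol_q(G_{xy})$ on $\sS_{xy}(\sK)$, natural in $\sK$, such that
\begin{equation}\label{EqU}
LU(1\otimes m)L^{-1}=\sum_{k,l}v_kv_l^*\otimes u(U_{kl})m\qquad\text{on }V\odot\cD_y.
\end{equation}
Here $(v_k)$ is an orthonormal weight basis of $V$.
\end{Prop}

\begin{proof}
By Lemma \ref{LemL} and $\alpha(Z)m=mZ$,
\[\alpha(Z)_1\,g_2mL_2^{-1}=g_2m\,R_{21}Z_1R_{21}^{-1}L_2^{-1}=g_2mL_2^{-1}\,Z_1.\]
So each entry of the left side of \eqref{EqU} is an $\cA$-linear map $\cD_y\to(H_x\otimes\sK)^\infty$. It sends $e_y$ to a vector of weight $t_y$. Hence it is the restriction of a unique element of $\sS_{xy}(\sK)$, and this defines $u$. On $V\otimes V'$ the left side is $g_1(g_2mL_2^{-1})L_1^{-1}$. So the matrices $\mathbf u=(u(U_{kl}))$ are multiplicative, and $u$ is a unital homomorphism. In particular $\mathbf u$ is invertible, with inverse $(u(S(U_{kl})))$.

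For $m,m'\in\sS_{xy}(\sK)$ we have, as sesquilinear forms on $V\odot\cD_y$,
\[(gm)^*x\,(gm')=m^*\alpha(Z)m'=\langle m,m'\rangle\,L^*yL.\]
Multiplying by $L^{-1}$ on both sides gives
\[\langle\mathbf u(v\otimes m),x\,\mathbf u(v'\otimes m')\rangle=\langle v\otimes m,yv'\otimes m'\rangle.\]
As $\mathbf u$ is invertible, it is adjointable and $\mathbf u^*x\mathbf u=y$.
\end{proof}

\begin{Lem}\label{LemProd}
The unitary \eqref{EqComp} maps $\sS_{xy}(\sK)\odot\sS_{yz}(\sK')$ into $\sS_{xz}(\sK\otimes\sK')$. On this subspace $u(f)$ acts as $u(f_{(1)})\otimes u(f_{(2)})$.
\end{Lem}

\begin{proof}
Let $m\in\sS_{xy}(\sK)$ and $\lambda=2n\rho$. Write $\mathbf u^{-1}(v_\lambda\otimes m)=\sum_jv_j\otimes m_j$. By triangularity, $L^{-1}(v_\lambda\otimes\eta)=v_\lambda\otimes b^{-n}\eta$. So for $\xi\in\cD_y\odot\sK'$, equation \eqref{EqU} gives
\[v_\lambda\otimes b^{-n}m\xi=U\sum_j(1\otimes m_j)L^{-1}(v_j\otimes\xi).\]
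The operators $U$ and $m_j$ are bounded, so $\|b^{-n}m\xi\|\leq C'\|b^{-n'}\xi\|$ for some $C'$ and $n'$. Hence $m\otimes1$ maps $(H_y\otimes\sK')^\infty$ continuously into $(H_x\otimes\sK\otimes\sK')^\infty$, and \eqref{EqU} extends to this domain. This proves the first claim. The second follows from
\[LU^{\sK}U^{\sK'}(m\otimes1)m'L^{-1}=\big(LU^{\sK}mL^{-1}\big)\big(LU^{\sK'}m'L^{-1}\big).\qedhere\]
\end{proof}

\subsection{Density}

We now show that there are enough smooth intertwiners, by reduction to rank one.

\begin{Lem}\label{LemRank}
The representation $\sK_i$ is admissible, and $\sS_{xy}(\sK_i)$ is dense in $\sM_{xy}(\sK_i)$.
\end{Lem}

\begin{proof}
Take a reduced word of $w_0$ which ends in $i$, and write $\sK_{w_0}=\sK'\otimes\sK_i$. On $H\otimes\sK_{w_0}\otimes L^2(T)$ the operator $\alpha(Z_\rho)$ is injective and acts trivially on the last leg. So $\sK_{w_0}$ is admissible. As $\sK'$ weakly contains the counit, $\alpha(p_x)$ is non-zero on $H_x\otimes\sK'$. Hence $H_x\otimes\sK'$ contains $H_x$, and $H_x\otimes\sK_{w_0}$ contains $H_x\otimes\sK_i$. So $\sK_i$ is admissible.

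On $H_x\otimes\sK_i$ we have $\alpha(Z_{\varpi_j})=Z_{\varpi_j}\otimes1$ for $j\neq i$. In $V_{\varpi_i}$, let $v_0$ be the highest weight vector and $v_1$ a unit multiple of $F_iv_0$. On $\sK_i$ we have $U(v_0\otimes\kappa)=v_0\otimes a\kappa+v_1\otimes\gamma\kappa$. Here $\gamma$ is diagonal and injective, and $|\gamma|a^*=q_ia^*|\gamma|$. Thus
\[\alpha(Z_{\varpi_i})=Z_{00}\otimes a^*a+Z_{01}\otimes a^*\gamma+Z_{10}\otimes\gamma^*a+Z_{11}\otimes\gamma^*\gamma,\]
with $Z_{00}=Z_{\varpi_i}$ and $|Z_{00}|Z_{01}=q_i^2Z_{01}|Z_{00}|$.

The diagonalizable operator $Y=|Z_{00}|^{-1}\otimes\gamma^*\gamma$ commutes with each of the four terms, and with the $Z_{\varpi_j}\otimes1$. So it commutes with $\alpha(p_y)$. It therefore suffices to show that an eigenvector $\eta$ of $Y$ in the range of $\alpha(p_y)$ is smooth.

On an eigenspace of $Y$, the operator $Z_{00}\otimes1$ is a constant multiple of $1\otimes\gamma^*\gamma$. Hence, on that eigenspace, each of the four terms maps $\Dom(1\otimes|\gamma|^{-n})$ into $\Dom(1\otimes|\gamma|^{-n-1})$. Now $\eta$ is an eigenvector of $\alpha(Z_{\varpi_i})$ with non-zero eigenvalue. By induction, it lies in the domain of all powers of $1\otimes|\gamma|^{-1}$, and so of $|Z_{\varpi_i}|^{-1}\otimes1$. It is also an eigenvector of $Z_{\varpi_j}\otimes1$ for $j\neq i$. So $\eta\in(H_x\otimes\sK_i)^\infty$.
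\end{proof}

\begin{Prop}\label{PropDense}
Let $\sK$ be a normal representation of $M$. Then $\sS_{xy}(\sK)$ is dense in $\sM_{xy}(\sK)$. For $f\in\Pol(G_q)$ there is one closed operator $\bar u(f)$ affiliated with $P$ which, for every such $\sK$, acts on $\sM(\sK)$ as the closure of $u(f)$.
\end{Prop}

\begin{proof}
The representation $L^2(T)$ is admissible. The range of $\alpha(p_y)$ on $H\otimes L^2(T)$ is $e_y\otimes L^2(T)$, which consists of smooth vectors. Lemmas \ref{LemRank} and \ref{LemProd} now give density for $\sK=\sK_{w_0}\otimes L^2(T)$. By (G2), every normal representation is contained in a multiple of this one, and density follows by naturality.

The operator $u(f)$ is adjointable on a dense domain, hence closable. By naturality its closures are compatible with all intertwiners between normal representations. This gives the last claim.
\end{proof}

\subsection{The corner entries}

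Put $\lambda^*=-w_0\lambda$. For normal $\sK$, consider on $H\otimes\sK$ the injective normal operator
\[C_\lambda=|Z_{\lambda^*}|^{-1/2}\otimes\gamma_\lambda.\]

\begin{Lem}\label{LemCorner}
$C_\lambda$ commutes with the $\alpha(p_y)$, and $\bar u(\gamma_\lambda)=|t_y^\lambda|^{-1/2}C_\lambda$ on $\sM_{xy}(\sK)$. Moreover, $C_\lambda\,\alpha(|Z_\lambda|)^{-1/2}$ commutes with $\alpha(N)$.
\end{Lem}

\begin{proof}
By (G1) the phase of $\gamma_\lambda$ is central in $M$. For $a\in\cA$ of degree $\nu$, (G1) also gives
\[|C_\lambda|^{is}\alpha(a)|C_\lambda|^{-is}=q^{-is(\lambda,\nu)}\alpha(a).\]
The unitaries $\alpha(|Z_\lambda|)^{is/2}$ satisfy the same relation. This proves the first and the last claim.

The corner entry of \eqref{EqU} is $u(\gamma_\lambda)m=C_\lambda m|Z_\lambda|^{-1/2}$, by triangularity of $L$. The spectral projections of $|C_\lambda|$ commute with $b\otimes1$. So they preserve the dense subspace $\sS_{xy}(\sK)$, which is therefore a core.
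\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof (of Theorem \ref{Theo1})]
Take $\sK=L^2(G_q)$, $\sM_{xy}=\sM_{xy}(\sK)$ and $\sS_{xy}=\sS_{xy}(\sK)$.

\emph{Statement 1} follows from Propositions \ref{PropRefl} and \ref{PropN}. If $I$ is not central, $H$ is infinite-dimensional and $\varphi(r_y)=\Tr(d^{-1})=\infty$.

\emph{Statement 2} follows from Propositions \ref{PropU} and \ref{PropDense} and Lemma \ref{LemProd}, except for faithfulness. Let $\mathfrak J$ be the kernel of $u$ on $\sS_{xy}$. By naturality it is the same for all faithful normal representations of $M$.

For $t\in T$, the character $\mathbb C_t$ of $C(G_q)$ is admissible. The space $\sM_{xx}(\mathbb C_t)$ is spanned by the unitary implementing $t$ on $H_x$. Since $L$ commutes with the diagonal action of $T$, equation \eqref{EqU} shows that $u$ acts on this line as evaluation at $t$. Apply Lemma \ref{LemProd} to $\mathbb C_t\otimes\sK$ and $\sK\otimes\mathbb C_t$. It shows that $\mathfrak J$ is invariant under left and right translation by $T$.

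Suppose $\mathfrak J\neq0$. The finitely many minimal primes over $\mathfrak J$ are also invariant, as $T$ is connected. By (G3), $\mathfrak J$ then contains a power of $\gamma_\rho^*\gamma_\rho$. On $\gamma_\rho$ the two involutions differ by a non-zero scalar, so this contradicts the injectivity in Lemma \ref{LemCorner}.

\emph{Statement 3.} Let $\tau$ be a unitary in the commutant of $Q$. It preserves each $\sM_{xy}$. So $\tilde\tau(m\xi)=(\tau m)\xi$ defines a unitary on $H\otimes\sK$ which commutes with $\alpha(N)$ and with the $1_x\otimes1$.

Since $\Gamma(Q)\subseteq Q\otimes Q$, the operator $\tau\otimes1$ commutes with $\Gamma(\bar u(\gamma_\lambda))$. By Lemma \ref{LemCorner} for $\sK\otimes\sK$, this means that $\tilde\tau\otimes1$ commutes with
\[|Z_{\lambda^*}|^{-1/2}\otimes\Delta(\gamma_\lambda)=\sum_k|Z_{\lambda^*}|^{-1/2}\otimes U_{-,k}\otimes U_{k,+}.\]
Here $-$ and $+$ label the lowest and highest weight vectors of $V_\lambda$. The $U_{k,+}$ are linearly independent. Slicing the last leg, we find that $\tilde\tau$ commutes with each closed operator $Y_k=|Z_{\lambda^*}|^{-1/2}\otimes U_{-,k}$, and so with its adjoint.

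The column $(Y_k^*)_k$ has absolute value $|Z_{\lambda^*}|^{-1/2}\otimes1$, and its polar part is the isometry $(1\otimes U_{-,k}^*)_k$. So $\tilde\tau$ commutes with all $1\otimes U_{-,k}^*$, and by (G1) with $1\otimes M$. As $\alpha(N)$ and $1\otimes M$ generate $N\otimes M$, we get
\[\tilde\tau=\sum_x1_x\otimes\tau_x\qquad\text{with }\tau_x\in M'.\]
This holds for every $\tau$, so $Q\supseteq\alpha(p)(N\otimes M)\alpha(p)$.

Next we use that $1\otimes\tau$ commutes with $\Gamma(Q)$. On $H\otimes\sK\otimes\sK$ it corresponds to $\sum_y\alpha(1_y)\otimes\tau_y$. This operator commutes with the images under $\id\otimes\Delta$ of $\alpha(N)$ and of $\alpha(p)(N\otimes M)\alpha(p)$. These two algebras generate $N\otimes M$, so the operator commutes with $N\otimes1\otimes1$.

Hence, for each normal functional $\psi$ on $B(\sK)$, the element $z=\sum_y\psi(\tau_y)1_y$ satisfies $\alpha(z)\in Z(N)\otimes M$. So $z$ generates a subrepresentation of $G_q$ inside the centre $Z(N)$. The torus acts trivially on it, so it is a trivial representation. By ergodicity $z$ is a scalar. Thus all the $\tau_y$ are equal, and $\tau$ commutes with $P$. This proves $Q=P$.

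\emph{Statement 4.} In the picture (G2), $\alpha(p)$ acts trivially on $L^2(T)$. So $P\cong B(\sM(\sK_{w_0}))\otimes L^\infty(T)$, and $\sM(\sK_{w_0})$ is infinite-dimensional because $(\id\otimes h)\alpha(p)$ is a non-zero scalar. By (G2) and Proposition \ref{PropN}, $\Phi$ has density a multiple of $|C_\rho|^2$ with respect to $\int_T\Tr(\,\cdot\,)\,dt$. Since $d_y=C|t_y^\rho|$, Lemma \ref{LemCorner} gives the formula for $\varphi$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{Theo2})]
Here $\Sigma_x$ consists of the long roots (it is empty for $n=1$), and $W_x$ has index 2 in $W$. A reflection in a short root sends $x$ to $-x$, where $-1$ is the non-trivial central element of $G$. So $I=\{x,-x\}$, $\rho_{-x}=\rho_x$ and $t_{-x}=-t_x$.

Let $\vartheta$ be the $^*$-automorphism of $\cU^{\mathrm{ev}}$ which fixes the $E_i$ and multiplies $K_{2\mu}$ by the value of $\mu$ on $-1$. It sends $Z$ to $(-1)Z$, so it preserves $\cA$ and commutes with $\alpha$. We may identify $H_{-x}$ with the space $H_x$, with the action twisted by $\vartheta$. Then $\vartheta$ is the flip of $N=B(H_x)\oplus B(H_x)$, and $L$ is the same operator on both summands. For $n=1$, $\vartheta$ is the antipodal map of the Podle\'s sphere.

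The fixed point algebra $N^\vartheta\cong B(H_x)$ is a type I factor. It contains the $|Z_\lambda|$, and it carries an ergodic action satisfying (A). Proposition \ref{PropRefl}, with a one-point base, gives a unimodular locally compact quantum group $(\tilde P,\Gamma,\varphi)$. Its Haar weight is infinite, so it is not compact. It acts on
\[\mathrm{Hom}_{N^\vartheta}(H_x,H_x\otimes\sK)=\sM_{xx}(\sK)\oplus\sM_{x,-x}(\sK).\]
The grading $\epsilon$ is natural in $\sK$, so it lies in $\tilde P$.

Under our identification, $\sM_{yz}(\sK)$ and $\sM_{-y,-z}(\sK)$ are the same space of operators, with the same smooth vectors and the same representation $u$. So the composition of intertwiners defining $\Gamma$ is given on each pair of summands by \eqref{EqComp}. This yields $\Gamma(\epsilon)=\epsilon\otimes\epsilon$, and statement 2 follows from Lemma \ref{LemProd} and Theorem \ref{Theo1}. The proofs of statements 3 and 4 apply with $N^\vartheta$ in place of $N$. For statement 3 only the first half of the argument is needed, since $N^\vartheta$ is a factor.
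\end{proof}

\begin{thebibliography}{99}
\bibitem{DC1} K. De Commer, Equivariant Morita equivalences between Podle\'s spheres, arXiv preprint (2011).
\bibitem{DC2} K. De Commer, On a correspondence between $SU_q(2)$, $\widetilde E_q(2)$ and $\widetilde{SU}_q(1,1)$, \emph{Comm. Math. Phys.} 304 (2011).
\bibitem{DC3} K. De Commer, Galois objects and cocycle twisting for locally compact quantum groups, \emph{J. Operator Theory} 66 (2011).
\bibitem{DC4} K. De Commer, Quantisation of semisimple real Lie groups, \emph{Arch. Math. (Brno)} 60 (2024).
\bibitem{DCM} K. De Commer and M. Matassa, Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices, \emph{Adv. Math.} 366 (2020).
\bibitem{DCMo} K. De Commer and S. T. Moore, Representation theory of the reflection equation algebra I: A quantization of Sylvester's law of inertia, arXiv preprint.
\bibitem{DCN} K. De Commer and S. Neshveyev, Quantum flag manifolds as quotients of degenerate quantized universal enveloping algebras, \emph{Transform. Groups} 20 (2015).
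\bibitem{DK} C. De Concini and V. Kac, Representations of quantum groups at roots of 1, \emph{Progr. Math.} 92, Birkh\"auser (1990).
\bibitem{Eno} M. Enock, Measured quantum groupoids in action, \emph{M\'em. Soc. Math. Fr.} 114 (2008).
\bibitem{FY} R. Fioresi and R. Yuncken, Quantized semisimple Lie groups, arXiv:2403.17180.
\bibitem{HLT} T. Hodges, T. Levasseur and M. Toro, Algebraic structure of multiparameter quantum groups, \emph{Adv. Math.} 126 (1997).
\bibitem{Hos} M. Hoshino, Semisimple module categories with fusion rules of the compact flag manifold type, arXiv:2510.12057.
\bibitem{Jan} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc. (1996).
\bibitem{Jos} A. Joseph, \emph{Quantum groups and their primitive ideals}, Springer (1995).
\bibitem{Kna} A. Knapp, \emph{Lie groups beyond an introduction}, second edition, Birkh\"auser (2002).
\bibitem{KK} E. Koelink and J. Kustermans, A locally compact quantum group analogue of the normalizer of $SU(1,1)$ in $SL(2,\mathbb C)$, \emph{Comm. Math. Phys.} 233 (2003).
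\bibitem{Kor} L. Korogodsky, Quantum group $SU(1,1)\rtimes\mathbb Z_2$ and ``super-tensor'' products, \emph{Comm. Math. Phys.} 163 (1994).
\bibitem{KS} L. Korogodski and Y. Soibelman, \emph{Algebras of functions on quantum groups, Part I}, Amer. Math. Soc. (1998).
\bibitem{KV} J. Kustermans and S. Vaes, Locally compact quantum groups in the von Neumann algebraic setting, \emph{Math. Scand.} 92 (2003).
\bibitem{Les} F. Lesieur, Measured quantum groupoids, \emph{M\'em. Soc. Math. Fr.} 109 (2007).
\bibitem{NT} S. Neshveyev and L. Tuset, Quantized algebras of functions on homogeneous spaces with Poisson stabilizers, \emph{Comm. Math. Phys.} 312 (2012).
\bibitem{RY} N. Reshetikhin and M. Yakimov, Quantum invariant measures, \emph{Comm. Math. Phys.} 224 (2001).
\bibitem{VY} C. Voigt and R. Yuncken, \emph{Complex semisimple quantum groups and representation theory}, Lecture Notes in Math. 2264, Springer (2020).
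\bibitem{Wor} S. L. Woronowicz, Unbounded elements affiliated with C$^*$-algebras and non-compact quantum groups, \emph{Comm. Math. Phys.} 136 (1991).
\end{thebibliography}

\end{document}
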